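\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{hp}{Assumption}

\title{A low-rank splitting of optimal complexity for thermal states\\
of spin chains with slowly decaying interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the cost of computing thermal states of quantum spin chains whose pair interactions are bounded by the power $-\alpha$ of the distance, for $1\le\alpha<2$. Quasi-polynomial algorithms are known for $\alpha>2$, and the case of slower decay was posed as an open problem. Our method splits the interactions into a stiff part, whose flow is represented exactly in low-rank form, and a non-stiff remainder, which is truncated. For $n$ sites, any fixed temperature and inverse-polynomial accuracy, it yields a matrix product operator at cost $\exp(n^{\nu+o(1)})$, where $\nu=(4-2\alpha)/3$. We prove that this exponent is optimal. At a sufficiently low constant temperature, ranks $\exp(cn^\nu)$ are necessary. Under the randomized exponential time hypothesis, no classical algorithm of any kind approximates the partition function with a smaller exponent.
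\end{abstract}

\section*{Key words}
Stiff matrix differential equation, low-rank splitting, matrix product operator, Gibbs state, long-range interaction, exponential time hypothesis\\
MSC: 65L04, 65F55, 68Q17, 82B10

\section{Introduction}

Low-rank tensor formats are a standard tool for computing equilibrium properties of quantum many-body systems. For chains with short-range interactions, their efficiency is well understood, see, e.g., \cite{H06,MSVC15,KAA21}. In many experiments, however, the interactions decay only like a power of the distance \cite{D23}. If the decay is slow enough, even a one-dimensional system can have a phase transition \cite{Dy69}. This is the regime that we study here.

We consider the matrix differential equation
\begin{equation}\label{eq}
\dot X(t)=-HX(t),\qquad X(0)=\mathrm{Id},\qquad
H=\sum_{j=1}^n h_j+\sum_{1\le j<k\le n}h_{jk},
\end{equation}
on $(\C^d)^{\otimes n}$. The Hermitian terms $h_j$ and $h_{jk}$ act on the indicated sites and satisfy
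\begin{equation}\label{decay}
\norm{h_j}\le 1,\qquad \norm{h_{jk}}\le |j-k|^{-\alpha}.
\end{equation}
Otherwise they are arbitrary. The solution $X(\beta)=\ee^{-\beta H}$ is the unnormalized thermal state at inverse temperature $\beta$, and $Z=\tr X(\beta)$ is the partition function. Our aim is to compute both with a small relative error.

For $\alpha>2$, Achutha, Kim, Kimura and Kuwahara \cite{AKKK25} construct a low-rank approximation of $X(\beta)$ with error $\eps$ in time $\exp(O(\beta\log^3(n/\eps)))$. Approximations of polynomial rank are shown to exist in \cite{K25}. Both results use that the interaction across any cut of the chain is bounded independently of $n$. For $\alpha<2$ its norm can be of order $n^{2-\alpha}$, and estimates that are exponential in this norm give at best the cost $\exp(n^{2-\alpha})$. The outlook of \cite{AKKK25} asks for the optimal complexity of simulating long-range systems, and whether the method extends to $\alpha<2$. At high temperature, partition functions with summable interactions can be approximated in polynomial time \cite{PZC26}. At an arbitrary fixed temperature, a recent algorithm for general interaction graphs needs time $2^{O(n/(\log n)^{1/4})}$ \cite{Eq26}.

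In the present work we answer both questions for pair interactions with $1\le\alpha<2$. The complexity is $\exp(n^{\nu+o(1)})$ with
\begin{equation}\label{nu}
\nu=\nu(\alpha)=\tfrac23\,(2-\alpha).
\end{equation}
The upper bound is attained by a deterministic method. The matching lower bound is unconditional for the ranks. For arbitrary algorithms it holds under the randomized exponential time hypothesis.

Our starting point is the low-rank splitting of Ostermann, Piazzola and Walach \cite{OPW19}. They separate a stiff part, whose exact flow is compatible with the low-rank format, from a non-stiff part. Only the latter is truncated, and the resulting error does not depend on the stiffness. At a cut of a spin chain, the interactions inside the two halves form such a stiff part. For $\alpha<2$, however, the interaction across the cut is stiff as well. We therefore apply the same separation to this interaction itself.

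Several further ingredients are borrowed. Decomposing a matrix into a part of low rank and a part of small norm goes back to \cite{FK99}. Such decompositions give additive approximations of $\log Z$ for dense quantum systems \cite{BCGW22}, and the power $2/3$ is familiar from the mean-field error of classical Ising models \cite{JKR19}. The errors in these works grow with $n$, whereas ours tend to zero. Our partition of the interactions is that of hierarchical matrices \cite{Ha99}, which was used for Trotter steps in \cite{LSTT23}. The splitting error is estimated by commutator scaling in the spirit of \cite{CSTWZ21}. The use of H\"older's inequality and of inclusion--exclusion follows \cite{H06,MSVC15}.

The outline is as follows. Section~\ref{example} explains the exponent \eqref{nu} in a simple case. We construct the integrator in Section~\ref{method} and state the main results in Section~\ref{main}. The error and the cost are analysed in Section~\ref{proofs}, and the lower bounds are proved in Section~\ref{lower}. Section~\ref{ext} treats higher dimensions and real time.

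\section{A motivating example}\label{example}

Consider two groups of classical spins $x,y\in\{\pm1\}^L$ at a distance of order $L$. They interact through an $L\times L$ matrix $J$ with entries $\pm L^{-\alpha}$. We ask for the rank needed to approximate the $2^L\times2^L$ matrix with entries $\exp(x^{\mathsf T}Jy)$. Let the signs of $J$ be those of a $K\times K$ Hadamard matrix, each entry being repeated on a square of side $L/K$.

There are two ways to proceed. First, $x^{\mathsf T}Jy$ depends on $x$ only through $K$ partial sums. The exact rank is therefore at most $(L+1)^K$, however strong the interaction is. Second, we have
\[
|x^{\mathsf T}Jy|\le L\norm J=L^{2-\alpha}/\sqrt K .
\]
A Taylor polynomial of degree $M=O(1+L^{2-\alpha}/\sqrt K)$ thus has a small relative error, and its rank is at most $(L+1)^M$. The first way suits small $K$, where the problem is stiff. The second suits large $K$, where it is not. The worst case is $K\approx L^{2-\alpha}/\sqrt K$, that is, $K\approx L^\nu$.

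A general matrix $J$ requires both devices at once. In the quantum problem \eqref{eq} there are two more difficulties. The terms do not commute, so the stiff flows have to be applied repeatedly, and every application multiplies the rank. We can therefore afford only $n^{o(1)}$ time steps. Moreover, a small error made in one substep may be amplified exponentially by the others.

\section{A low-rank splitting for thermal states}\label{method}

We write $\norm\cdot_q$ for the Schatten norms and $\norm\cdot=\norm\cdot_\infty$ for the operator norm. A \emph{matrix product operator}, or tensor train, with ranks $r_1,\dots,r_{n-1}$ is a matrix
\[
Y=\sum_{i_1=1}^{r_1}\cdots\sum_{i_{n-1}=1}^{r_{n-1}}
Y_1(i_1)\otimes Y_2(i_1,i_2)\otimes\dots\otimes Y_n(i_{n-1}),
\]
where the cores $Y_j$ take values in $\C^{d\times d}$. If all ranks are one, we speak of a \emph{product operator}. For a matrix $G$ given as a sum of terms acting on one or two sites, the \emph{local strength} $g(G)$ is the maximum over $j$ of the sum of the norms of the terms that act on site $j$. The letter $C$ denotes constants that depend only on $d$.

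\subsection{Blocks and layers}\label{blocks}

For $L=1,2,4,\dots$, divide the positive integers into consecutive intervals of length $L$, called dyadic. Two of them, $I$ to the left of $I'$, form a \emph{block} of level $L$ if they are not adjacent but their parents of length $2L$ are. Two neighbouring sites also form a block of level one. We intersect all intervals with $\{1,\dots,n\}$ and discard blocks with an empty side.

Every pair $j<k$ lies in exactly one block $I\times I'$. For $k>j+1$, it is found at the largest level at which the intervals of $j$ and $k$ are neither equal nor adjacent. In a block of level $L$ we have $L\le k-j<4L$. Hence there are $O(\log n)$ levels and $O(n)$ blocks, and a cut between two consecutive sites is crossed by $O(1)$ blocks per level.

Let $\Sigma$ be the orthogonal basis of the Hermitian $d\times d$ matrices consisting of $e_{ss}$, $e_{st}+e_{ts}$ and $\ii(e_{st}-e_{ts})$, $s<t$, where the $e_{st}$ are the matrix units. All its elements have eigenvalues in $\{-1,0,1\}$. In particular $\tr|\sigma|=\tr\sigma^2$, so the coefficients of $h_{jk}$ in the product basis are bounded by $\norm{h_{jk}}$. A \emph{coupling} $b=(I,I',\sigma,\sigma')$ consists of a block and two elements of $\Sigma$. Denoting the set of couplings by $\B$, we have
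\[
H=\sum_j h_j+\sum_{b\in\B}V_b,\qquad
V_b=\sum_{j\in I,\,k\in I'}J_{jk}\,\sigma_j\sigma'_k,\qquad |J_{jk}|\le L^{-\alpha},
\]
with a real matrix $J$ that depends on $b$. The operators $\sigma_j$ and $\sigma'_k$ occurring in one coupling all commute.

An interval belongs to at most five blocks of its level. Nine colours therefore suffice to colour the blocks of a level so that blocks of equal colour have no common site. The couplings with the same level, colour, $\sigma$ and $\sigma'$ form a \emph{layer}. The terms $h_j$ form one more layer. The number of layers is $s\le C\log n$.

\subsection{The stiff and the non-stiff subproblems}

For a coupling $b$ of level $L$ we put $K_b=\lceil L^\nu\rceil$. Note that $K_b\le L$ and $L^{2-\alpha}\le K_b^{3/2}$.

\begin{lemma}\label{dec}
Every coupling can be written as
\begin{equation}\label{split}
V_b=\sum_{l=1}^{K_b}c_lA_lA_l'+R_b,\qquad
A_l=\sum_{j\in I}u_{lj}\sigma_j,\quad A'_l=\sum_{k\in I'}v_{lk}\sigma'_k,
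\end{equation}
where the $c_l$ are real and the $u_{lj}$, $v_{lk}$ are integers of modulus at most $2L^3$. The remainder has the form $R_b=\sum_{j,k}J'_{jk}\sigma_j\sigma'_k$ and satisfies $\norm{R_b}\le2K_b$ and $g(R_b)\le2$.
\end{lemma}

\begin{proof}
Let $a=L^{-\alpha}$ and $K=K_b$, and let $J_K$ consist of the $K$ leading terms of the singular value decomposition of $J$. Since $\norm J_2\le La$, we have $\norm{J-J_K}\le La/\sqrt K$. The matrix $J-J_K$ arises from $J$ by an orthogonal projection from the left, and also by one from the right. Its columns and rows thus have Euclidean norm at most $\sqrt L\,a$, and absolute sum at most $La$.

Round the entries of the singular vectors towards zero to multiples of $1/(2L^3)$, and move the scaling factors into the $c_l$. The singular values add up to at most $L^2a$, so each entry of $J_K$ changes by at most $a/L$. Let $J'$ be the difference between $J$ and the rounded matrix. Its absolute row and column sums are at most $La+a\le2$, and $\norm{J'}\le La/\sqrt K+a\le2La/\sqrt K$. The eigenvalues of $R_b$ are of the form $x^{\mathsf T}J'y$ with $|x_j|,|y_k|\le1$. Hence $\norm{R_b}\le2L^2a/\sqrt K\le2K$.
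\end{proof}

The terms $c_lA_lA'_l$ constitute the stiff part. Their flows have an exact representation whose length does not depend on $c_l$ or on the time. Indeed, $A_l$ has integer eigenvalues in $[-2L^4,2L^4]$. Expressing its spectral projections by a discrete Fourier transform of length $T=4L^4+1$, we obtain
\begin{equation}\label{stiff}
\ee^{-tc_lA_lA'_l}=\frac1T\sum_{a=-2L^4}^{2L^4}\ \sum_{k=0}^{T-1}
\ee^{2\pi\ii k(A_l-a)/T}\,\ee^{-tc_laA'_l},\qquad t\in\C .
\end{equation}
Since $A_l$ and $A'_l$ are sums of one-site terms, this is a sum of $T^2$ product operators.

The remainder $R_b$ is the non-stiff part. We mark it with a complex variable $z_b$ and expand its flow as
\begin{equation}\label{nonstiff}
\ee^{-tz_bR_b}=\prod_{j\in I,\,k\in I'}\ \sum_{i\ge0}
\frac{(-tz_bJ'_{jk})^i}{i!}\,(\sigma_j\sigma'_k)^i .
\end{equation}

\subsection{The integrator}

For $z=(z_b)_{b\in\B}$, replace $R_b$ by $z_bR_b$ in \eqref{split}. This gives
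\[
H(z)=H+\sum_{b\in\B}(z_b-1)R_b=H_1(z)+\dots+H_s(z),
\]
where the last sum runs over the layers. By Lemma~\ref{dec}, we have $g(H_i(z))\le7$ if all $|z_b|\le2$. The flow of a layer is the product of the flows \eqref{stiff} and \eqref{nonstiff} of its couplings, because they commute. The flow of the layer $\sum_jh_j$ is a product operator.

We compose these flows by the Strang splitting and raise its order by the triple jump \cite{Su90,Y90}:
\begin{align*}
S_2(t)&=\ee^{-tH_1(z)/2}\cdots\ee^{-tH_s(z)/2}\,\ee^{-tH_s(z)/2}\cdots\ee^{-tH_1(z)/2},\\
S_{p+2}(t)&=S_p(\theta_pt)\,S_p((1-2\theta_p)t)\,S_p(\theta_pt),\qquad
\theta_p=\big(2-2^{1/(p+1)}\big)^{-1}.
\end{align*}
For even $p$ and arbitrary matrices $H_i(z)$, it holds that $S_p(t)=\ee^{-tH(z)}+O(t^{p+1})$ as $t\to0$. Each layer occurs at most $3^p$ times in $S_p$. Since $4\theta_p-1<5$, the moduli of its coefficients add up to at most $5^{p/2}\le3^p-1$.

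Given $\beta$ and a tolerance $\eps$, we choose
\begin{equation}\label{par}
\begin{gathered}
\Lambda=\log(\beta n/\eps),\qquad p=2\lceil\sqrt\Lambda\,\rceil,\qquad \Gamma=7\cdot3^ps,\\
N=\big\lceil(4n/\eps)^{1/p}(4\beta\Gamma)^{1+1/p}\big\rceil,\qquad
M_b=\big\lceil9\beta K_b+\log_2(4|\B|/\eps)\big\rceil .
\end{gathered}
\end{equation}
The \emph{full-rank splitting} with step size $\tau=\beta/N$ is the entire function
\[
F(z)=S_p(\tau)^N .
\]
Let $\mathcal T_b$ remove from a power series all terms of degree greater than $M_b$ in $z_b$. The \emph{low-rank splitting} is
\begin{equation}\label{Y}
Y=\Big(\prod_{b\in\B}\mathcal T_b\Big)F\,\Big|_{z=\mathbf 1},\qquad\mathbf 1=(1,\dots,1).
\end{equation}
The stiff flows are thus never truncated. The degree of a remainder is limited over the whole time interval and not in each substep, which will prevent the amplification of errors. The cores of $Y$ are given explicitly in Section~\ref{cost}.

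\section{The main results}\label{main}

\begin{hp}\label{hyp}
We assume the following.
\begin{enumerate}[label=(\textit{\alph*})]
\item The matrix $H$ is of the form \eqref{eq} with $n\ge2$, and \eqref{decay} holds for some $1\le\alpha<2$.
\item The inverse temperature and the tolerance satisfy $\beta\ge1$ and $0<\eps\le1$.
\end{enumerate}
\end{hp}

Let us comment on this setting. We do not require translation invariance, smoothness of the couplings, decay of correlations or a sign condition. Constant factors in \eqref{decay} and values $\beta<1$ are covered by rescaling $H$. The cost of our method is the number of arithmetic operations and evaluations of elementary functions. As usual, a singular value decomposition is counted as polynomial in the size of the matrix.

\begin{theorem}[Error and cost of the low-rank splitting]\label{upper}
Under Assumption~\ref{hyp}, the approximation \eqref{Y} satisfies
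\[
\norm{\ee^{-\beta H}-Y}_q\le\eps\,\norm{\ee^{-\beta H}}_q\qquad\text{for all }1\le q\le\infty .
\]
It is a matrix product operator. Its ranks and the cost of computing its cores are at most
\begin{equation}\label{bound}
\exp\Big(\beta\,n^{\nu}\,\ee^{C\sqrt{\log(\beta n/\eps)}}\Big),\qquad \nu=\frac{4-2\alpha}3,
\end{equation}
where $C$ depends only on $d$.
\end{theorem}

For $\beta=n^{o(1)}$ and $\eps=n^{-O(1)}$, the bound \eqref{bound} is $\exp(n^{\nu+o(1)})$. The trace of $Y$ against a product operator costs polynomially many operations in $n$ and the ranks. The case $q=1$ therefore gives $Z$ with relative error $\eps$, and thermal expectations of product observables of norm one with error $O(\eps)$, within a bound of the same form.

The lower bounds hold already for \emph{Ising chains}. These are the diagonal Hamiltonians $H(x)=-\sum_{j<k}J_{jk}x_jx_k$, $x\in\{\pm1\}^n$, with $|J_{jk}|\le|j-k|^{-\alpha}$. The \emph{randomized exponential time hypothesis} states that, for some $c>0$, no bounded-error randomized algorithm decides 3-SAT with $k$ variables in time $O(2^{ck})$.

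\begin{theorem}[Optimality of the exponent]\label{opt}
For every $1\le\alpha<2$ there exists $\beta_0\ge1$ such that the following holds for each fixed $\beta\ge\beta_0$.
\begin{enumerate}[label=(\textit{\alph*})]
\item For every sufficiently large power of two $n$, there is an Ising chain such that every matrix product operator $Y$ with $\norm{\ee^{-\beta H}-Y}_1\le Z/2$ has $r_{n/2}\ge\exp(n^\nu/500)$.
\item Assume the randomized exponential time hypothesis, and let $\nu'<\nu$. Then no classical randomized algorithm approximates the partition function of Ising chains with rational couplings within a factor of two, with probability $2/3$, in time $\exp(O(n^{\nu'}))$.
\end{enumerate}
\end{theorem}

In particular, the quasi-polynomial ranks of \cite{AKKK25} do not extend to any $\alpha<2$. In view of \cite{PZC26}, a restriction on the temperature is needed in (\textit{b}) when $\alpha>1$.

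For the proof of Theorem~\ref{upper} we write the error as the sum of two terms:
\begin{enumerate}[label=(\roman*)]
\item the error of the full-rank splitting, $E_{sp}=\ee^{-\beta H}-F(\mathbf 1)$;
\item the error caused by truncating the non-stiff parts, $E_{lr}=F(\mathbf 1)-Y$.
\end{enumerate}
We estimate them in turn and then count the ranks.

\section{Detailed analysis of the integrator}\label{proofs}

Assumption~\ref{hyp} is in force throughout this section. We repeatedly use H\"older's inequality $\norm{B_1\cdots B_k}_q\le\prod_i\norm{B_i}_{kq}$ and the identity $\norm{\ee^{-tH/k}}_{kq}^k=\norm{\ee^{-tH}}_q$.

\subsection{The error of the full-rank splitting}

Besides the error at $z=\mathbf 1$, we need a stability estimate for complex $z$.

\begin{prop}\label{sp}
For $1\le q\le\infty$ we have $\norm{E_{sp}}_q\le(\ee^{\eps/4}-1)\norm{\ee^{-\beta H}}_q$. If all $|z_b|\le2$, then
\begin{equation}\label{stab}
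\norm{F(z)}_q\le\exp\Big(\frac\eps4+2\beta\sum_{b\in\B}|z_b-1|K_b\Big)\norm{\ee^{-\beta H}}_q .
\end{equation}
\end{prop}

The norms of the stiff parts do not appear in \eqref{stab}. The proof relies on the following bound for the local error. It restricts the step size in terms of local strengths only, and it allows for the negative coefficients of $S_p$.

\begin{lemma}\label{loc}
Let all $|z_b|\le2$ and $0\le4\Gamma\tau\le1$. Then $U(t)=\ee^{tH(z)}S_p(t)$ satisfies
\[
\norm{U(\tau)-\mathrm{Id}}\le\exp\big(n(4\Gamma\tau)^{p+1}\big)-1 .
\]
\end{lemma}

\begin{proof}
Write $U(t)=\ee^{-tG_0}\ee^{-tG_1}\cdots\ee^{-tG_m}$, where $G_0=-H(z)$ and the other $G_l$ are multiples of layers. By the choice of $\Gamma$, we have $\sum_lg(G_l)\le\Gamma$. Differentiation gives $\dot U=\Theta U$ with the entire function
\[
\Theta(t)=-\sum_{l=0}^m\ee^{-t\,\mathrm{ad}\,G_0}\cdots\ee^{-t\,\mathrm{ad}\,G_{l-1}}\,G_l,
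\qquad(\mathrm{ad}\,G)h=[G,h].
\]
If $h$ acts on at most $i$ sites, then $[G_l,h]$ is a sum of operators acting on at most $i+1$ sites, whose norms add up to at most $2i\,g(G_l)\norm h$. For a term $h$ acting on at most two sites, it follows that
\[
\norm{[G_{l_k},\dots[G_{l_1},h]\dots]}\le2^k(k+1)!\,g(G_{l_1})\cdots g(G_{l_k})\norm h .
\]
The norms of all terms of all $G_l$ add up to at most $n\Gamma$. Expanding the exponentials and using the multinomial theorem, we find for complex $|t|\le1/(4\Gamma)$ that
\[
\norm{\Theta(t)}\le n\Gamma\sum_{k\ge0}(k+1)(2\Gamma|t|)^k\le4n\Gamma .
\]
Since $U(t)=\mathrm{Id}+O(t^{p+1})$, the function $\Theta=\dot UU^{-1}$ vanishes to order $p$ at zero. The maximum principle for $t^{-p}\Theta(t)$ yields $\norm{\Theta(t)}\le4n\Gamma(4\Gamma|t|)^p$ on the same disc. Gronwall's inequality on $[0,\tau]$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sp}]
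The choice \eqref{par} gives $Nn(4\Gamma\tau)^{p+1}\le\eps/4$, and in particular $4\Gamma\tau\le1$. By Lemma~\ref{loc},
\begin{equation}\label{mult}
F(z)=\big(\ee^{-\tau H(z)}(\mathrm{Id}+E)\big)^N,\qquad(1+\norm E)^N\le\ee^{\eps/4}.
\end{equation}
For $z=\mathbf 1$ we multiply out. By H\"older's inequality, a term with $k$ factors $E$ has $q$-norm at most $\norm E^k\norm{\ee^{-\beta H}}_q$. Summing over the terms with $k\ge1$ proves the bound for $E_{sp}$.

For general $z$, let $W=H(z)-H$. The Lie--Trotter formula and H\"older's inequality give
\begin{equation}\label{LT}
\norm{\ee^{-\tau(H+W)}}_{Nq}
=\lim_{k\to\infty}\big\lVert(\ee^{-\tau H/k}\ee^{-\tau W/k})^k\big\rVert_{Nq}
\le\ee^{\tau\norm W}\norm{\ee^{-\tau H}}_{Nq}.
\end{equation}
Lemma~\ref{dec} shows that $\norm W\le2\sum_b|z_b-1|K_b$. Applying H\"older's inequality to \eqref{mult} and inserting \eqref{LT}, we arrive at \eqref{stab}.
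\end{proof}

\subsection{The truncation error}

\begin{prop}\label{lr}
For $1\le q\le\infty$ we have $\norm{E_{lr}}_q\le\ee^{\eps/4}(\ee^{\eps/4}-1)\norm{\ee^{-\beta H}}_q$.
\end{prop}

\begin{proof}
Expanding $\prod_b(1-(1-\mathcal T_b))$ in \eqref{Y} gives
\[
E_{lr}=-\sum_{\emptyset\ne\mathcal S\subset\B}(-1)^{|\mathcal S|}F_{\mathcal S},\qquad
F_{\mathcal S}=\Big(\prod_{b\in\mathcal S}(1-\mathcal T_b)\Big)F\,\Big|_{z=\mathbf 1}.
\]
Fix $\mathcal S$ and put $z_b=1$ for $b\notin\mathcal S$. Then $F_{\mathcal S}$ is the sum of those Taylor coefficients in the remaining variables whose degrees satisfy $k_b>M_b$ for all $b\in\mathcal S$. We apply Cauchy's estimate on the torus $|z_b|=2$, $b\in\mathcal S$, where $|z_b-1|\le3$. Together with \eqref{stab} and $\sum_{k>M}2^{-k}=2^{-M}$, it yields
\[
\norm{F_{\mathcal S}}_q\le\ee^{\eps/4}\norm{\ee^{-\beta H}}_q\prod_{b\in\mathcal S}2^{-M_b}\ee^{6\beta K_b}.
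\]
Since $\ee^6<2^9$, each factor of the product is at most $\delta=\eps/(4|\B|)$. The claim follows from $\sum_{\mathcal S\ne\emptyset}\delta^{|\mathcal S|}=(1+\delta)^{|\B|}-1\le\ee^{\eps/4}-1$.
\end{proof}

\subsection{Proof of Theorem~\ref{upper}}\label{cost}

\begin{proof}[Proof of Theorem~\ref{upper}]
By Propositions~\ref{sp} and \ref{lr}, the relative error is at most $\ee^{\eps/2}-1\le\eps$. It remains to construct the cores.

A coupling $b$ of level $L$ occurs $N'\le3^pN$ times in $F(z)$. At every occurrence we insert the expansions \eqref{stiff} and \eqref{nonstiff}, which converge absolutely. A \emph{label} $\lambda_b$ is a choice of one summand in each of the sums belonging to $b$. It determines a monomial $w_b(\lambda_b)z_b^{\deg\lambda_b}$ and, for every occurrence, a product operator acting on $I\cup I'$. The truncation $\mathcal T_b$ keeps exactly the labels of degree at most $M_b$. Their set $\mathcal L_b$ satisfies
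\begin{equation}\label{count}
|\mathcal L_b|\le(4L^4+1)^{2K_bN'}\,(N'L^2+1)^{M_b}.
\end{equation}
The first factor counts the choices in \eqref{stiff}. The second bounds the number of multisets of at most $M_b$ elements taken from the at most $N'L^2$ factors in \eqref{nonstiff}.

Once all labels are fixed, every factor of $F$ is a product operator. Therefore
\[
Y=\sum_{(\lambda_b)\in\prod_b\mathcal L_b}\ \prod_{b\in\B}w_b(\lambda_b)\ \bigotimes_{j=1}^nW_j .
\]
Here $W_j$ is the time-ordered product of the $d\times d$ matrices acting on site $j$. It depends only on the labels of the couplings that involve $j$. As summation index $i_j$ we take the tuple of labels of all couplings that cross the cut between $j$ and $j+1$. The core $Y_j(i_{j-1},i_j)$ is zero if the two tuples disagree on a common coupling. Otherwise it equals $W_j$ times the weights $w_b(\lambda_b)$ of the couplings whose leftmost site is $j$. These cores represent $Y$ exactly.

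From \eqref{par} and $s\le C\log n$ we get $N'\le\beta\ee^{C\sqrt\Lambda}$ and $M_b\le C\beta K_b\Lambda$. Hence \eqref{count} implies
\begin{equation}\label{rank}
\log r_j\le\beta\,\ee^{C\sqrt\Lambda}\sum_{b\text{ crosses the cut }j}K_b .
\end{equation}
The sum has at most $C\log n$ terms, each bounded by $2n^\nu$. This proves \eqref{bound} for the ranks. Finally, the decompositions \eqref{split} and each of the $d^2r_{j-1}r_j$ entries of a core are computed with a number of operations that is polynomial in $\beta n/\eps$. After increasing $C$, the total cost also obeys \eqref{bound}.
\end{proof}

\section{Optimality of the exponent}\label{lower}

We now show that the worst case of Section~\ref{example} really occurs. At low temperature, a long interval of the chain can be made to behave like a single spin. About $K\approx n^\nu$ such spins can then be coupled arbitrarily with strength $K^{-1/2}$.

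\subsection{Ordered intervals}

We use a version of Dyson's hierarchical model \cite{Dy69}. Fix a rational $\alpha_1\in[\alpha,2)$. On an interval whose length $\ell$ is a power of two, put $J_{jk}=2^{-\lceil\alpha_1i\rceil}$ if the smallest dyadic interval containing $j$ and $k$ has length $2^i$. This is an Ising chain in the sense of Section~\ref{main}. Let $Z_0$ be its partition function. Under its Gibbs measure, the magnetization $\mu=\ell^{-1}\sum_jx_j$ is a symmetric random variable in $[-1,1]$. The following form of Dyson's result has a short proof, which we include.

\begin{lemma}\label{dyson}
For every $\rho>0$ there is $\beta_0\ge1$ such that $\E|\mu|\ge1-\rho$ for all $\beta\ge\beta_0$ and all $\ell$.
\end{lemma}

\begin{proof}
Let $e_i=\E|\mu|$ for $\ell=2^i$, so that $e_0=1$. The magnetizations $\mu'$ and $\mu''$ of the two halves are distributed like two independent copies for $\ell=2^{i-1}$, reweighted by $\exp(\beta\kappa_i\mu'\mu'')$. Here
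\[
\kappa_i=4^{i-1}2^{-\lceil\alpha_1i\rceil}\ge2^{(2-\alpha_1)i}/8 .
\]
By symmetry, their moduli are reweighted by $\cosh(\beta\kappa_i|\mu'||\mu''|)$. The law of each modulus is thus reweighted by a nondecreasing function, and its mean is at least $e_{i-1}$. With $t=\min(|\mu'|,|\mu''|)$ we have
\[
|\mu|=\tfrac12(|\mu'|+|\mu''|)-t\,\mathbf 1_{\{\mu'\mu''<0\}} .
\]
Given the moduli, the event $\mu'\mu''<0$ has probability at most $\ee^{-2\beta\kappa_it^2}$. Since $t\ee^{-2\beta\kappa_it^2}\le(\beta\kappa_i)^{-1/2}$, we obtain $e_i\ge e_{i-1}-(\beta\kappa_i)^{-1/2}$. The series $\sum_i\kappa_i^{-1/2}$ converges, which proves the claim.
\end{proof}

In what follows, $\rho\le1/100$ is a rational absolute constant, specified in Section~\ref{time}, and $\beta_0$ is taken from Lemma~\ref{dyson}.

Let $n=2K\ell$ with powers of two $K$ and $\ell$. We place $2K$ copies of the hierarchical model side by side. From now on $\mu,\mu'\in[-1,1]^K$ denote the vectors of magnetizations in the left and in the right half of the chain. Given a real $K\times K$ matrix $G$, we couple every site of the $u$th left interval to every site of the $v$th right interval with strength $G_{uv}/\ell^2$. These couplings are bounded by $n^{-\alpha}$, and hence admissible, if
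\begin{equation}\label{adm}
\max_{u,v}|G_{uv}|\le\frac{n^{2-\alpha}}{4K^2}.
\end{equation}
The partition function of the resulting chain is
\begin{equation}\label{zeta}
Z=Z_0^{2K}\zeta,\qquad\zeta=\E\exp(\beta\mu^{\mathsf T}G\mu').
\end{equation}
Here and below, $\E$ refers to independent intervals.

\subsection{A lower bound for the ranks}

\begin{proof}[Proof of Theorem~\ref{opt}(a)]
Let $K$ be the largest power of two with $K\le n^\nu/2$. Let $\Omega$ be an orthogonal $K\times K$ matrix with entries $\pm K^{-1/2}$, and take $G=\Omega/(2\beta)$. Then \eqref{adm} holds. Denote by $P(x,y)$ the Gibbs probability of the configurations $x$ and $y$ in the two halves, and let $Q$ be the matrix with entries $\sqrt{P(x,y)}$.

We first show that $\norm Q$ is small. With independent copies $\mu_1,\mu_2,\mu_1',\mu_2'$ of the vector $\mu$, we have
\[
\norm Q^4\le\tr(QQ^{\mathsf T})^2
=\zeta^{-2}\,\E\exp\big(\tfrac14(\mu_1+\mu_2)^{\mathsf T}\Omega(\mu_1'+\mu_2')\big).
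\]
A symmetric variable $\xi\in[-1,1]$ satisfies $\E\ee^{t\xi}\le\ee^{t^2/2}$. Averaging over $\mu_1'$ and $\mu_2'$ therefore bounds the last expectation by $\E\exp(|\mu_1+\mu_2|^2/16)$. The square of a component of $\mu_1+\mu_2$ lies in $[0,4]$ and has mean at most $2$. By convexity, the expectation is at most $((1+\ee^{1/4})/2)^K\le\ee^{0.14K}$.

Averaging over the signs of $\mu'$ gives $\zeta=\E\prod_v\cosh t_v$ with $t_v=\frac12\mu'_v(\Omega^{\mathsf T}\mu)_v$. Independence, symmetry and Lemma~\ref{dyson} yield $\E t_v^2\ge0.99^4/4$ and $\E t_v^4\le3/16$. From Jensen's inequality and $\log\cosh t\ge t^2/2-t^4/12$ we get $\log\zeta\ge0.1K$. Altogether, $\norm Q\le\ee^{-K/100}$.

Now let $Y$ be as in the theorem. The diagonal of $Y/Z$, viewed as a matrix $\widetilde P(x,y)$, has rank $r\le r_{n/2}$ and satisfies $\sum_{x,y}|P-\widetilde P|\le1/2$. By Auerbach's lemma, the column space of $\widetilde P$, equipped with the $\ell^1$ norm, has a basis of unit vectors $f_1,\dots,f_r$ whose coefficient functionals have norm one. Thus $\widetilde P(x,y)=\sum_if_i(x)f'_i(y)$, where $\sum_y|f'_i(y)|\le\sum_{x,y}|\widetilde P|\le3/2$. It follows that
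\[
\frac12\le\sum_{x,y}\min(P,|\widetilde P|)
\le\sum_{i=1}^r\sum_{x,y}Q(x,y)\sqrt{|f_i(x)|\,|f'_i(y)|}
\le r\sqrt{3/2}\,\norm Q .
\]
Hence $r\ge\ee^{K/100}/3$. Since $K>n^\nu/4$, the claim follows for large $n$.
\end{proof}

\subsection{A lower bound for the running time}\label{time}

We use the following standard consequence of the randomized exponential time hypothesis. \emph{There are absolute constants $\Delta$ and $\rho_0>0$ such that, for no $\kappa<1$, a bounded-error randomized algorithm approximates the size of the maximum cut of graphs with $m$ edges and degrees at most $\Delta$ to relative error $\rho_0$ in time $\exp(O(m^\kappa))$.} It is obtained by combining the sparsification lemma \cite{IPZ01}, the PCP theorem with quasi-linear size \cite{Di07}, and the linear-size approximation-preserving reductions of \cite{PY91}. We fix $\rho\le\min(1/100,\rho_0/30)$.

A sparse graph cannot be inserted directly, because \eqref{adm} permits only weak couplings. We spread it over a dense matrix by a random embedding of $\ell^2$ into $\ell^1$, cf.\ \cite{FLM77}.

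\begin{proof}[Proof of Theorem~\ref{opt}(b)]
Consider a graph with $m$ edges and degrees at most $\Delta$, where $m$ is large. Its maximum cut has size $c_*\in[m/2,m]$, and at most $2m$ vertices are not isolated. Let $K$ be the smallest power of four with $K\ge4m/\rho^2$. Adding or removing isolated vertices, we may assume that there are $K$ vertices. Define the $m\times K$ matrix $B$ by $(Bx)_e=(x_u-x_{u'})/2$ for each edge $e=\{u,u'\}$, oriented arbitrarily. For $x\in\{\pm1\}^K$, the vector $Bx$ has entries in $\{-1,0,1\}$, and the number $c(x)$ of its nonzero entries is the size of the cut defined by $x$.

Let $\Xi$ be an $m\times K$ matrix of independent random signs, and put
\[
G=\gamma K^{-1/2}B^{\mathsf T}\Xi,\qquad\gamma=16/\rho^2 .
\]
Its entries are bounded by $\gamma\Delta K^{-1/2}$. Thus \eqref{adm} holds for a power of two $n\ge2K$ with $n=O(K^{1/\nu})=O(m^{1/\nu})$. A bilinear form attains its maximum over a product of cubes at vertices, so that
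\[
\Phi:=\max_{x,y\in[-1,1]^K}x^{\mathsf T}Gy
=\gamma K^{-1/2}\max_{x\in\{\pm1\}^K}\sum_{v=1}^K|(\Xi^{\mathsf T}Bx)_v| .
\]

For fixed $x$, the last sum has mean $K\varphi(c(x))$, where $\varphi(c)$ is the expected modulus of a sum of $c$ random signs. The function $\varphi$ is nondecreasing, and $\varphi(c)\sim\sqrt{2c/\pi}$ as $c\to\infty$. Changing one of the $mK$ entries of $\Xi$ changes the sum by at most two. By the bounded differences inequality, a deviation from the mean by more than $\rho K\sqrt m$ has probability at most $2\ee^{-\rho^2K/2}\le2\ee^{-2m}$. There are at most $4^m$ different vectors $Bx$. With probability tending to one as $m\to\infty$, we therefore have
\begin{equation}\label{Phi}
\bigg|\frac{\Phi}{\gamma\sqrt{Km}}-\sqrt{\frac{2c_*}{\pi m}}\bigg|\le2\rho .
\end{equation}
In particular, $\Phi\le\gamma\sqrt{Km}$ in this event.

Next we relate $\Phi$ to \eqref{zeta}. Write each magnetization as the product of its modulus and an independent uniform sign. With probability $4^{-K}$, the $2K$ signs agree with a given maximizing pair of vertices. Conditioning on this event and using Jensen's inequality and Lemma~\ref{dyson}, we find
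\begin{equation}\label{sand}
(1-\rho)^2\beta\Phi-K\log4\le\log\zeta\le\beta\Phi .
\end{equation}

Suppose that an algorithm as in the theorem exists. Its success probability can be increased by taking medians. Applied to $Z$ and to $Z_0$, it provides a number $\omega$ with $|\omega-\log\zeta|\le(2K+1)\log2$. By \eqref{sand}, we have $|\omega/\beta-\Phi|\le2\rho\Phi+4K$. Moreover, $K\le16m/\rho^2$ implies $4K\le\rho\gamma\sqrt{Km}$. Combining these estimates with \eqref{Phi} gives
\[
\bigg|\frac{\omega}{\beta\gamma\sqrt{Km}}-\sqrt{\frac{2c_*}{\pi m}}\bigg|\le5\rho .
\]
The square root exceeds $1/2$. Squaring thus determines $c_*$ with relative error less than $30\rho\le\rho_0$. Up to a polynomial factor, the total time is $\exp(O(m^{\nu'/\nu}))$. This contradicts the statement at the beginning of this subsection.
\end{proof}

\section{Extensions and further results}\label{ext}

\subsection{Lattices of higher dimension}

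Let the $n$ sites form a cube in $\mathbb Z^D$, ordered lexicographically, and let \eqref{decay} hold in the maximum distance with $\alpha\ge D$. Then Theorem~\ref{upper} remains valid with $\nu$ replaced by
\begin{equation}\label{nuD}
\max\Big\{1-\frac1D,\ \frac43-\frac{2\alpha}{3D}\Big\}
\end{equation}
and with $C$ depending on $d$ and $D$. To see this, replace the intervals of Section~\ref{blocks} by dyadic cubes, calling two cubes adjacent if they touch. A cube of side $h$ has $L=h^D$ sites, and the entries of its couplings are bounded by $L^{-\alpha/D}$. A bounded number of colours per level still suffices. Sections~\ref{method} and \ref{proofs} therefore apply up to \eqref{rank}, with $K_b=\lceil L^{\nu(\alpha/D)}\rceil$. A cut is now crossed by $O((n/L)^{1-1/D})$ blocks of level $L$. This level contributes $O((n/L)^{1-1/D}(1+L^{\nu(\alpha/D)}))$ to the sum in \eqref{rank}, and the extreme values $L=1$ and $L=n$ give \eqref{nuD}.

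Theorem~\ref{opt}(\textit{b}) carries over for $D\le\alpha<2D$, with the exponent $\nu(\alpha/D)$. Take the chains of Section~\ref{lower} for the decay rate $\alpha/D$. If the smallest dyadic interval containing two sites has length $2^i$, their coupling is at most $2^{-i\alpha/D}$ in modulus. Distributing the binary digits of $j-1$ cyclically among $D$ coordinates maps this interval into a box with sides at most $2\cdot2^{i/D}$. We add free sites to fill a cube. After multiplying $H$ by $2^{-\alpha}$ and $\beta$ by $2^\alpha$, condition \eqref{decay} holds on the lattice.

Under the same hypothesis, the exponent \eqref{nuD} is therefore optimal for $D=2$ and $2\le\alpha\le5/2$, and for the dipolar decay $\alpha=D=3$.

\subsection{Real time and remaining cases}

The integrator can also be applied to $\ii H$. Formula \eqref{stiff} and Lemma~\ref{loc} are unchanged, and \eqref{LT} is replaced by $\norm{\ee^{-\tau(\ii H+W)}}\le\ee^{\tau\norm W}$. For $t\ge1$ we thus approximate $\ee^{-\ii tH}$ with error $\eps$ in the operator norm, at the cost \eqref{bound} with $t$ in place of $\beta$. We do not claim optimality in this case.

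Our results leave open the precise factor $n^{o(1)}$ between the upper and the lower bounds. They also do not cover $\alpha<1$, where the local strength can grow like a power of $n$, or interactions of more than two sites.

\end{document}
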